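# Markov semigroups with hypocoercive-type generator on oscillator networks: existence and non-existence of steady states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We first study finite networks of anharmonically pinned oscillators joined by harmonic springs, such as the lattice $\phi^4$ model, with Langevin heat baths at some sites. We prove that a steady state exists on every connected graph, for every non-empty set of baths and all positive temperatures. No controllability is assumed, and the noiseless dynamics may have undamped orbits of arbitrarily large energy. Under Hörmander's condition the steady state is unique and is approached at a stretched exponential rate. We then show that with anharmonic springs existence can fail. We construct a network of five oscillators with strictly convex polynomial potentials, controlled by its baths, which has no steady state at suitable finite temperatures.

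## 1 Introduction

This paper concerns Hamiltonian networks in which a few sites are in contact with heat baths. Their generators are of hypocoercive type: noise and friction act in a few directions and reach the others only through commutators with the Hamiltonian field. When the temperatures agree, the Gibbs measure is invariant. When they differ, no invariant measure is known in advance, and the first question in the theory of heat conduction is whether there is one. We describe our answers and then compare them with earlier work.

Kontis, Ottobre and Zegarliński [KOZ] developed an ergodic theory for hypocoercive-type generators without a reference measure, with heat bath models as a motivation. Their construction of invariant states takes a finite dimensional Lyapunov function as a hypothesis. For the standard anharmonic crystal, with quartic pinning and harmonic springs, finding any Lyapunov function is the main difficulty. A site of high energy oscillates so fast that it almost decouples from its neighbours. On a general graph several such sites can also interfere, so that their forces on the baths cancel exactly.

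In Section 2 we construct a Lyapunov function for this model on an arbitrary finite connected graph, with an arbitrary non-empty set of baths. Hence a steady state always exists. The new mechanism is that the noise removes energy from fast oscillations. This effect is much weaker than friction, but interference cannot cancel it.

In Section 3 we prove uniqueness and stretched exponential convergence under Hörmander's condition. This covers boxes in $\mathbb Z^d$ with baths on a face, and every connected graph with generic coefficients and even a single bath.

In Section 4 we show that confinement, convexity and controllability together do not guarantee a steady state. We construct networks with quartic springs which act as heat engines and store work in an internal oscillation for ever.

### 1.1 Relation with the literature

For the physical background see [BLR]. Existence for chains whose springs are at least as stiff as the pinning was proved in [EPR, EH, RT, Ca]. Cuneo, Eckmann, Hairer and Rey-Bellet [CEHR] extended this to networks. Their theorem requires that the baths control the graph, and that all springs have the same degree, no smaller than that of the pinning. For weakly anharmonic chains, recent quantitative results are in [Lu].

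When the pinning dominates, Hairer and Mattingly [HM] proved existence for a chain of three oscillators and left longer chains open. Chains of three and four rotors were treated in [CEP, CE2], and deterministic dissipation in long chains in [CEW, DLS]. These results draw the dissipation from friction. That cannot suffice on a general graph, where the noiseless energy need not decay at all. Hairer [H2] gave an example without a steady state in which one bath has infinite temperature, that is, noise without friction. We know of no earlier example with convex polynomial potentials and finite temperatures.

Several of our tools are borrowed.

- The resonant normal forms go back to Nekhoroshev [N]; see [DH] for their use in heat transport.
- Averaging by correctors was applied to these models in [HM]. Exponential Lyapunov functions with lower order terms in the exponent were patched together in [CE2].
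- Quadratic forms with mixed terms come from [He, V, KOZ].
- The engine of Section 4 works on the principle of the maser heat engine [SS].

In short, we settle the existence problem for the $\phi^4$ model on all finite networks, and we show that for general convex polynomial networks the answer is negative.

## 2 Existence of invariant states for networks with harmonic springs

Let $\mathcal G$ be a finite connected graph with $n$ vertices, and let $\mathcal B$ be a non-empty set of vertices. For $q,p\in\mathbb R^{\mathcal G}$ put
$$H=\sum_v\Big(\frac{p_v^2}2+U_v(q_v)\Big)+\sum_{\text{edges }vv'}V_{vv'}(q_v-q_{v'}),$$
$$L=\{\cdot,H\}+\sum_{b\in\mathcal B}\gamma_b\big(T_b\partial_{p_b}^2-p_b\partial_{p_b}\big).$$
Here $\{f,g\}=\partial_qf\cdot\partial_pg-\partial_pf\cdot\partial_qg$ and $\gamma_b,T_b>0$. All potentials are polynomials of even positive degree with positive leading coefficient, and we add a constant so that $H\ge1$. Since $LH\le C$, the diffusion does not explode and defines a Feller semigroup $P_t$. A *steady state* is an invariant probability measure.

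**Assumption (HS).** All the $U_v$ have the same degree $2k\ge4$, with leading coefficients $\alpha_v>0$. On each edge $V_{vv'}(r)=\kappa_{vv'}r^2/2$ with $\kappa_{vv'}>0$.

Let $\ell\ge1$ be an integer such that every vertex lies within distance $\ell$ of $\mathcal B$, and set $\sigma=2\ell(1-1/k)$.

**Theorem 2.1.** *Assume (HS) and let $0<\beta<\beta'<1/\max_bT_b$. There are a smooth function $\Phi\ge1$ and constants $c,C>0$ such that*
$$c\,e^{\beta H}\le\Phi\le Ce^{\beta'H},\qquad L\Phi\le C-cH^{-\sigma}\Phi. \tag{2.1}$$
*Consequently a steady state exists, and $e^{\beta H}$ is integrable with respect to every steady state.*

**Remark 2.1.** Take a bath site $b$ joined to two identical sites $1,2$, with even potentials. Without noise, the solutions with $q_b=0$ and $q_1=-q_2$ never lose energy, so the positivity of the temperatures is essential. With noise, the subspace $q_1=q_2$, $p_1=p_2$ is invariant. By (2.1) it carries a steady state different from the Gibbs measure. Thus uniqueness needs a further hypothesis.

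### 2.1 Strategy of proof of Theorem 2.1: dissipation through the Itô term

This subsection is only a guide. In the example of Remark 2.1, suppose that sites $1,2$ have large total energy $J$. They force a small, fast oscillation $w=w^{(1)}+w^{(2)}$ of $q_b$. Averaging over the fast motion gives
$$LJ\approx-\gamma_b\langle\dot w^2\rangle+\gamma_bT_b\langle\{w,\dot w\}\rangle .$$
The first term is the friction found in [HM]. It vanishes when $w^{(1)}=-w^{(2)}$. The second term is usually smaller by a factor $1/J$, but it has no cross terms, because functions of different oscillators Poisson commute. It is negative because the amplitude of $w^{(j)}$ decreases as the energy of site $j$ increases.

To use this we cover the high energy region by cells, in each of which the fast motion can be separated from the slow one despite resonances. We then show that the errors made in averaging are quadratic in the motion of the bath sites, up to terms smaller than the Itô term. Finally we add up exponentials of the local functions.

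### 2.2 Setting and notation

**Rescaling.** All statements below are for large $E$, and constants do not depend on $E$. Put
$$\varepsilon=E^{-1/(2k)},\quad\lambda=E^{(k-1)/(2k)}\ge\varepsilon^{-1},\quad q=E^{1/(2k)}x,\quad p=E^{1/2}y .$$
Then $H=E(h+W)$, where $h=\sum_vh_v$ and $h_v=y_v^2/2+\alpha_vx_v^{2k}$. The polynomial $W(x)$ has degree less than $2k$ and coefficients bounded by $C\varepsilon$.

In the rest of this section brackets are taken in $(x,y)$. With $X=\{\cdot,h+W\}$ and $Y_b=\{x_b,\cdot\}=\partial_{y_b}$ we have
$$L=\lambda X+\mathcal T,\qquad\mathcal T=\sum_b\gamma_b\big(T_bE^{-1}Y_b^2-y_bY_b\big).$$
Let $\kappa$ be the symmetric matrix with entries $\kappa_{vv'}$ on edges and zero elsewhere. Then
$$Xx_v=y_v,\qquad X^2x_v=-Q_v(x_v)+\lambda^{-2}(\kappa x)_v, \tag{2.2}$$
where the polynomial $Q_v(x)-2k\alpha_vx^{2k-1}$ has coefficients bounded by $C\varepsilon$. Also
$$Le^{\beta EG}=\beta E\,\mathcal N(G)\,e^{\beta EG},\qquad\mathcal N(G):=LG+\beta\sum_b\gamma_bT_b(Y_bG)^2. \tag{2.3}$$

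Away from the origin, $h_v$ has angle and action variables $(\theta_v,I_v)$. By homogeneity,
$$h_v=c_vI_v^{2k/(k+1)},\qquad\omega_v:=\frac{dh_v}{dI_v}=c_v'I_v^{(k-1)/(k+1)},\qquad x_v=I_v^{1/(k+1)}\mathsf c_v(\theta_v),$$
where $\mathsf c_v$ is smooth with mean zero. At the origin we put $I_v=\omega_v=0$. Let $\Sigma$ be the compact set of frequency vectors $\omega$ of points with $1/2\le h\le3$.

**Cells.** Set
$$M=5k(4\ell+3)+n+2,\qquad\delta_r=\varepsilon^{M^{-r}/10}\quad(0\le r\le n+2),\qquad K=1/\delta_{n+2}.$$
A *cell* is a pair $(\xi,\delta)$ with $\delta\in\{\delta_1,\dots,\delta_{n+1}\}$, $\xi\in[0,\infty)^{\mathcal G}$ and $\operatorname{dist}(\xi,\Sigma)\le\delta^{M-2}$, such that
$$m\cdot\xi=0\quad\text{or}\quad|m\cdot\xi|\ge\delta\qquad\text{for all }m\in\mathbb Z^{\mathcal G},\ |m|\le K. \tag{2.4}$$

**Lemma 2.1.** *There is a family $\Xi_E$ of at most $E^n$ cells such that every $\omega\in\Sigma$ satisfies $|\omega-\xi|\le\delta^{M-2}$ for one of them.*

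The proofs of this lemma and the next are in Appendix A. Given a cell, put $\nu=\delta^{4\ell+3}$ and $\tau=\nu^{5k}$. These are negative powers of $E$, and
$$K^{n+1}\le\delta^{-1},\qquad\delta^{M-2}=o(\tau),\qquad\lambda^{-1}\le\varepsilon\le\tau^{10}\le\nu^{100}.$$
The *fast* sites form the non-empty set $F=\{v:\xi_v\ne0\}$. For $v\in F$ we have $\xi_v\ge\delta$, and we define $I_v^*\ge c\delta^3$ by $\omega_v(I_v^*)=\xi_v$. Put
$$J=\sum_{v\in F}\big(h_v(I_v^*)+\xi_v(I_v-I_v^*)\big),\qquad\Delta=h-J .$$
Since $h_v$ is convex in $I_v$, with second derivative bounded below on bounded sets,
$$\Delta\ge\sum_{v\notin F}h_v+c\sum_{v\in F}\min\big(1,|I_v-I_v^*|^2\big),\qquad\Delta\le C|\omega-\xi|\ \text{ if }h\le3. \tag{2.5}$$
We use the coordinates
$$\zeta=\Big(\big(\theta_v,\ \nu^{-3}(I_v-I_v^*)\big)_{v\in F},\ \big(\nu^{-2}x_v,\ \nu^{-4}y_v\big)_{v\notin F}\Big).$$
Let $\mathcal D$ be the region where all non-angular coordinates lie in $(-1,1)$. By (2.5) they are $o(1)$ on $\{\Delta<4\tau\}$.

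We write $f=O(A)$ if $f$ and each of its $\zeta$-derivatives are bounded by $CA$. Here $C$ may depend on the order of the derivative, but not on $E$ or the cell. We call $f$ *negligible* if $f=O(E^{-2\ell-3})$.

In these coordinates the bracket has constant coefficients, of size $\nu^{-3}$ at fast sites and $\nu^{-6}$ at the others. Moreover
$$\{\cdot,h\}=D+S_0,\qquad D=\{\cdot,J\}=\xi\cdot\partial_\theta,$$
and the coefficients of $S_0$ are $O(\nu^2)$ and independent of $\theta$. At fast sites this follows from $\omega_v-\xi_v=O(\nu^3\delta^{-2})$.

**Averaging.** Let $\mathbb T_\xi$ be the closure of the group of translations $\theta\mapsto\theta+t\xi$. We write $\bar f=\langle f\rangle$ for the average over $\mathbb T_\xi$, and $\tilde f=f-\bar f$.

Choose a smooth odd function equal to $1/(is)$ for $|s|\ge1$. It lies in $H^1(\mathbb R)$, so it equals $\int\varrho(t)e^{ist}dt$ with $\varrho\in L^1$. Define
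$$\mathcal Rf=\int\varrho(\delta t)f(\theta+t\xi)\,dt .$$
Then $\mathcal R\bar f=0$, and $\mathcal R$ commutes with every $\mathbb T_\xi$-invariant differential operator. If $f=O(A)$, the Fourier modes with $|m|>K$ contribute $O(AE^{-N})$ for every $N$, which we write as $O(AE^{-\infty})$. Hence (2.4) gives
$$\mathcal Rf=O(A/\delta),\qquad D\mathcal Rf=\mathcal RDf=\tilde f+O(AE^{-\infty}). \tag{2.6}$$
Group the modes by the value of $m\cdot\xi$ and apply Parseval's identity on $\mathbb T_\xi$. There are at most $CK^n$ values with $|m|\le K$, each bounded by $CK$. Therefore, with errors $O(AE^{-\infty})$ and $O(A^2E^{-\infty})$ respectively,
$$|f|+|Df|\le C\delta^{-1}\langle f^2\rangle^{1/2},\qquad\langle(Df)^2\rangle\ge\delta^2\langle\tilde f^2\rangle. \tag{2.7}$$

### 2.3 Estimates in a cell

The aim of this subsection is the following local form of Theorem 2.1.

**Proposition 2.1.** *For each cell there is a smooth function $G$ on $\{\Delta<4\tau\}$ such that, uniformly in the cell,*
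$$G=J+o(\tau),\qquad|Y_bG|\le C,\qquad\mathcal N(G)\le-cE^{-1-\sigma}.$$

We need three lemmas.

**Lemma 2.2.** *There is a symplectic embedding $\Psi$ of $\mathcal D$, equal to $\mathrm{id}+O(\varepsilon\nu^{-7})$ in the coordinates $\zeta$, such that*
$$\mathsf H:=(h+W)\circ\Psi=h+Z+O(E^{-2\ell-4}),\qquad Z=\bar Z=O(\varepsilon).$$

Put $\mathsf x_v=x_v\circ\Psi$ and $\mathsf y_v=y_v\circ\Psi$. We transport $L,X,Y_b,\mathcal T,\mathcal N$ by $\Psi$ and keep their names. Since $\Psi$ is symplectic, $X=\{\cdot,\mathsf H\}$ and $Y_b=\{\mathsf x_b,\cdot\}$, and (2.2) holds for $\mathsf x,\mathsf y$. The symbols $x_j,y_j,\omega_j,J$ denote the same functions of $\zeta$ as before. Set
$$S=S_0+\{\cdot,Z\},\qquad\bar X=D+S,\qquad w_v=\tilde{\mathsf x}_v,\qquad u_b=Dw_b=Y_bJ .$$
The field $S$ is $\mathbb T_\xi$-invariant, with coefficients $O(\nu^2)$. The coefficients of $\lambda(X-\bar X)$ are negligible, and $\bar XJ=0$.

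For $j\in F$ let $\varphi_{j,i}=(\omega_j\partial_{\theta_j})^{-2i}x_j$, where all primitives have mean zero. Then $\varphi_{j,i}=O(\delta^{-2i})$.

**Lemma 2.3.** *If $0\le i\le\ell$ and $\operatorname{dist}(v,F)\ge i$, then*
$$w_v=\lambda^{-2i}\Big(\sum_{j\in F}(\kappa^i)_{vj}\,\varphi_{j,i}+O(\nu^4\delta^{-2i-2})\Big).$$

*Proof.* For $i=0$ this follows from Lemma 2.2. Let $i\ge1$. Then $v\notin F$, so $\mathsf x_v=O(\nu^2)$ and
$$Q_v(\mathsf x_v)-Q_v(\bar{\mathsf x}_v)=\pi_vw_v\quad\text{with }\pi_v=O(\nu^4).$$
Up to a negligible term, the oscillating part of (2.2) is
$$\bar X^2w_v+(\pi_vw_v)^\sim=\lambda^{-2}(\kappa w)_v .$$
The induction hypothesis applies to all neighbours of $v$. Also $\bar X^2\varphi_{j,i}=\varphi_{j,i-1}+O(\varepsilon\nu^{-6}\delta^{-2i})$. Hence the difference $e$ between $w_v$ and the asserted main term satisfies $\bar e=0$ and
$$\bar X^2e+(\pi_ve)^\sim=O(A),\qquad A=\lambda^{-2i}\nu^4\delta^{-2i}.$$
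If $e=O(B)$, then $D^2e=O(A+\nu^2B)$, and (2.6) gives $e=O(\delta^{-2}A+\nu B)$. Starting from $B=1$, finitely many iterations give $e=O(\delta^{-2}A)$. ∎

From now on
$$d=\operatorname{dist}(F,\mathcal B)\le\ell,\qquad a=\lambda^{-2d},\qquad\eta=a\delta^{-2d}.$$
Thus $w_b=O(\eta)$ for all $b\in\mathcal B$, and $a^2\ge E^{-\sigma}$.

**Lemma 2.4 (sign of the Itô term).** *If $d\ge1$, then $\sum_b\gamma_bT_b\langle Y_bu_b\rangle\le-ca^2$.*

*Proof.* Since $\bar u_b=0$, we have $\langle Y_bu_b\rangle=\langle\{w_b,Dw_b\}\rangle$. By Lemma 2.3, $w_b=a(\varphi+e)$ with $\varphi=\sum_j(\kappa^d)_{bj}\varphi_{j,d}$ and $e=O(\nu^4\delta^{-2d-2})$.

The function $\varphi$ depends only on the fast sites. So $\{\varphi,De\}$ and $\{e,D\varphi\}$ are $O(\nu\delta^{-4d-2})$, while $\{e,De\}=O(\nu^2\delta^{-4d-4})$. All three are $O(\delta)$. Different sites Poisson commute, and an integration by parts in $\theta_j$ gives
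$$\langle\{\varphi,D\varphi\}\rangle=\sum_{j\in F}(\kappa^d)_{bj}^2\ \xi_j\,\frac{d}{dI_j}\big\langle(\partial_{\theta_j}\varphi_{j,d})^2\big\rangle .$$
The last average is a positive constant times $I_j^{(2-4d(k-1))/(k+1)}$, and this exponent is negative. Its derivative is a negative constant times $\omega_j^{-4d-1}$. Since $\omega_j/\xi_j\to1$ and $\xi_j\le C$, the $j$-th summand is at most $-c(\kappa^d)_{bj}^2$. Finally, $(\kappa^d)_{bj}>0$ for a pair $b,j$ at distance $d$. ∎

*Proof of Proposition 2.1.* It suffices to construct $G$ on $\mathcal D$ for the transported operators. Indeed, $\Psi(\mathcal D)$ contains $\{\Delta<4\tau\}$ and $J\circ\Psi=J+o(\tau)$. Up to a negligible term, $\mathcal N(J)$ equals
$$f=\sum_b\gamma_b\big(T_bE^{-1}Y_bu_b-\mathsf y_bu_b+\beta T_bu_b^2\big).$$

Suppose first that $d=0$. Then $f=O(1)$, and $G=J-\lambda^{-1}\mathcal Rf$ satisfies $\mathcal N(G)=\bar f+O(\nu)$. Since $\mathsf y_b=X\mathsf x_b=u_b+O(\nu^2)$, we get
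$$\mathcal N(G)=-\sum_b\gamma_b(1-\beta T_b)\langle y_b^2\rangle+O(\nu).$$
For $b\in F\cap\mathcal B$ we have $\langle y_b^2\rangle=c\,h_b\ge c\delta^4$. So $\mathcal N(G)\le-c\delta^4$, which is more than required. Assume from now on that $d\ge1$.

*Step 1: a weight measuring the motion of the bath sites.* Put $\mathcal S=S/\nu$, whose coefficients are $O(\nu)$. Fix $N$, independent of $E$, with $\nu^N\le E^{-1}$. Let $\mathcal F$ be the list of the functions $\bar{\mathsf y}_b$ and $w_b/\eta$, $b\in\mathcal B$. They are all $O(1)$. Writing $g_i=\mathcal S^ig$, define the invariant functions
$$\mathfrak m_0^2=\sum_{g\in\mathcal F}\langle g^2\rangle,\qquad\mathfrak m^2=E^{-1}+\sum_{g\in\mathcal F}\sum_{i=0}^{N-1}\langle g_i^2\rangle .$$
Thus $E^{-1/2}\le\mathfrak m\le C$.

For $j=0,1,2$ we write $g=O_j(A)$ if
$$|\mathcal Wg|\le C_{\mathcal W}\,A\,\mathfrak m^{(j-r)_+}$$
for every word $\mathcal W$ in $\mathcal S$ and the derivatives $\partial_\zeta$, where $r$ is the number of factors $\partial_\zeta$ in $\mathcal W$. The definition and the Leibniz rule give the following.

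- $O_0(A)=O(A)\subset O_j(AE^{j/2})$.
- $O_i(A)\,O_j(B)\subset O_{i+j}(AB)$ for $i+j\le2$, and $\partial_\zeta$ maps $O_j(A)$ to $O_{j-1}(A)$ for $j\ge1$.
- The operators $\mathcal S$, $\langle\cdot\rangle$ and $\delta\mathcal R$ preserve $O_j(A)$.

Up to a negligible term, $\tilde{\mathsf y}_b=u_b+Sw_b$. We claim that
$$\bar{\mathsf y}_b=O_1(1),\qquad w_b,\ u_b,\ \tilde{\mathsf y}_b=O_1(\eta/\delta). \tag{2.8}$$
Only the words $\mathcal S^i$ need checking. For $i<N$ use the definition of $\mathfrak m$ and the first inequality in (2.7). For $i\ge N$ use $g_i=O(E^{-1})$.

Define $\bar{\mathcal T}$ by replacing $\mathsf x_b,\mathsf y_b$ with $\bar{\mathsf x}_b,\bar{\mathsf y}_b$ in $\mathcal T$. This operator is $\mathbb T_\xi$-invariant. The fields $Y_b$ and $\{w_b,\cdot\}$ have coefficients $O(\nu^{-6})$ and $O(\eta\nu^{-6})$. So (2.8) and the rules above give $f=O_2(\eta\nu^{-6})$ and
$$\mathcal T,\bar{\mathcal T}:O_2(A)\to O_2(A\nu^{-12}),\qquad\mathcal T-\bar{\mathcal T}:O_2(A)\to O_2(A\eta\nu^{-12}). \tag{2.9}$$

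*Step 2: removing the oscillating part of $f$.* The operator $\mathcal A=-\mathcal R(S+\lambda^{-1}\bar{\mathcal T})$ maps $O_2(A)$ to $O_2(A\nu/\delta)$. For a sufficiently large fixed $N'$ put
$$\phi=-\lambda^{-1}\sum_{i<N'}\mathcal A^i\mathcal Rf=O_2(\lambda^{-1}\eta\nu^{-7}).$$
By (2.6) the sum telescopes, and $(\lambda\bar X+\bar{\mathcal T})\phi+\tilde f$ is negligible. Then (2.9) gives
$$L\phi=-\tilde f+O_2(\lambda^{-1}\eta^2\nu^{-19}). \tag{2.10}$$
Up to a negligible term, the remaining average is
$$\bar f=\sum_b\gamma_b\Big(T_bE^{-1}\langle Y_bu_b\rangle-(1-\beta T_b)\langle u_b^2\rangle-\langle u_bSw_b\rangle\Big).$$
We have $\langle(Sw_b)^2\rangle\le\nu^2\eta^2\mathfrak m^2\le\nu a^2\mathfrak m^2$. Young's inequality, the second inequality in (2.7) and Lemma 2.4 now yield
$$a^{-2}\bar f\le-cE^{-1}-c\delta^2\sum_b\langle(w_b/\eta)^2\rangle+C\nu\,\mathfrak m^2. \tag{2.11}$$

*Step 3: absorbing the errors.* Introduce the mixed quadratic form
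$$\mathsf B=\sum_{g\in\mathcal F}\sum_{i=1}^{N-1}i(N-i)\langle g_{i-1}g_i\rangle=O_2(\delta^{-2}).$$
We have $\mathcal S(g_{i-1}g_i)\ge g_i^2-\frac12g_{i-1}^2-\frac12g_{i+1}^2$. The second difference of $i(N-i)$ is $-2$, and $g_N=O(E^{-1})$. Summing,
$$\mathcal S\mathsf B\ge\mathfrak m^2-C(E^{-1}+\mathfrak m_0^2). \tag{2.12}$$
Next, by (2.8),
$$L\mathsf H=\sum_b\gamma_b(T_bE^{-1}-\mathsf y_b^2)\le CE^{-1}-c\sum_b\bar{\mathsf y}_b^2+C\nu\,\mathfrak m^2. \tag{2.13}$$
Define
$$G=J+\phi+\delta^2a^2\,\mathsf H-\frac{\delta^3a^2}{\lambda\nu}\,\mathsf B .$$
Then $G=J+o(\tau)$. Since $Y_b\mathsf H=\mathsf y_b$, we have $Y_bG=u_b+O_1(\lambda^{-1}\eta\nu^{-13})$. Using $D\mathsf B=0$, (2.9) and (2.10), we find
$$\mathcal N(G)=\bar f+\delta^2a^2L\mathsf H-\delta^3a^2\mathcal S\mathsf B+O_2(\lambda^{-1}\eta^2\nu^{-19}).$$
The last term is at most $C\nu a^2\mathfrak m^2$. Inserting (2.11)–(2.13) gives
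$$a^{-2}\mathcal N(G)\le-(c-C\delta^2)E^{-1}-(c\delta^2-C\delta^3)\,\mathfrak m_0^2-(\delta^3-C\nu)\,\mathfrak m^2 .$$
For large $E$ the right side is at most $-c/(2E)$. ∎

### 2.4 Proof of Theorem 2.1

Let $\chi$ be smooth, with values in $[0,1]$, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Put
$$\Phi=1+\sum_{E}\ \sum_{(\xi,\delta)\in\Xi_E}\chi(\Delta/\tau)\,e^{\beta E(G+\tau)},$$
where $E$ runs over all sufficiently large powers of $2$. On the support of a summand, $H$ is comparable to $E$. So $\Phi$ is smooth, and at most $CH^n$ summands are non-zero at any point. On that support
$$E(G+\tau)=H+E\big(\tau-\Delta+o(\tau)\big). \tag{2.14}$$
This gives $\Phi\le Ce^{\beta'H}$.

If $H$ is large, choose $E$ with $E\le H<2E$. By Lemma 2.1 and (2.5), some cell has $\Delta=o(\tau)$ at the given point. Hence $\Phi\ge e^{\beta H}$ there.

By (2.3) and Proposition 2.1, the terms of $L\Phi$ in which $\chi$ is not differentiated add up to at most $-cH^{-\sigma}(\Phi-1)$. The other terms are supported where $\Delta\ge2\tau$. Since $\tau\ge E^{-1/2}$, (2.14) bounds their sum by
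$$CH^Ce^{\beta H-c\sqrt H}=o(H^{-\sigma}\Phi).$$
This proves (2.1).

Dynkin's formula now gives
$$\frac1t\int_0^tP_s(H^{-\sigma}\Phi)(z)\,ds\le C+\frac{C\Phi(z)}t .$$
The time averages of the law are therefore tight, and their limit points are steady states. For any steady state $\mu$, truncate $H^{-\sigma}\Phi$, integrate against $\mu$ and let $t\to\infty$. This gives $\mu(H^{-\sigma}\Phi)\le C$. Applying it with a slightly larger $\beta$ completes the proof. ∎

## 3 Ergodic properties of the semigroup

Let $X_0$ be the first order part of $L$.

**Assumption (H).** The fields $\partial_{p_b}$, $b\in\mathcal B$, and their iterated brackets with each other and with $X_0$ span the tangent space at every point.

By Hörmander's theorem, $P_t$ then has a density $p_t(z,z')$ which is jointly smooth for $t>0$. Following [CEHR], we say that $\mathcal B$ *controls* $\mathcal G$ if all vertices can be reached from $\mathcal B$ by repeatedly adding a vertex that is the only unreached neighbour of a reached one.

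**Theorem 3.1.** *Assume (HS) and (H). The steady state $\mu$ is unique, and for every $\beta>0$ there are $c,C>0$ such that*
$$\|P_t(z,\cdot)-\mu\|_{TV}\le Ce^{\beta H(z)}\exp\big(-ct^{1/(1+\sigma)}\big).$$
*Under (HS), condition (H) holds in each of the following cases:*

*(a) $\mathcal B$ controls $\mathcal G$;*

*(b) for each $v$, the numbers $\alpha_{v'}\kappa_{vv'}^{2k-2}$ are distinct as $v'$ runs over the neighbours of $v$.*

The constants depend on the network, and we do not claim that the exponent is optimal. The following standard lemma does not need (HS). Its proof, based on [H1], is in Appendix A.

**Lemma 3.1.** *Assume (H). For every $z$ and every non-empty open set $O$ there is $t>0$ with $P_t(z,O)>0$. Moreover, there is a ball $B$ such that, for every compact set $\mathcal C$, $\inf_{\mathcal C\times B}p_t>0$ for all large $t$.*

*Proof of Theorem 3.1.* We use the following result of [DFG], as in [CE2]. Suppose that compact sets are petite and a skeleton chain is irreducible. Suppose that $\Phi\ge1$ has compact sublevel sets and $L\Phi\le-\varphi(\Phi)$ outside a compact set, with $\varphi$ positive, increasing, differentiable and concave. Then the invariant probability is unique and
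$$\|P_t(z,\cdot)-\mu\|_{TV}\le\frac{C\Phi(z)}{\varphi(\mathcal H^{-1}(t))},\qquad\mathcal H(s)=\int_1^s\frac{dr}{\varphi(r)}.$$
Lemma 3.1 gives the first two hypotheses. Theorem 2.1 gives the third with $\varphi(s)=cs/(C+\log s)^\sigma$. Since $\mathcal H(s)\le C(1+\log s)^{1+\sigma}$, the rate follows.

To check (H), let $\mathcal M$ be the $C^\infty$-module generated by the fields listed there, and let $\mathcal V=\{e\in\mathbb R^{\mathcal G}:e\cdot\partial_p\in\mathcal M\}$. Bracketing with $X_0$ gives $e\cdot\partial_q\in\mathcal M$ for $e\in\mathcal V$. If $\partial_{p_v}\in\mathcal M$, then $[\partial_{q_v},X_0]$ shows that $e=(\kappa_{vv'})_{v'}\in\mathcal V$. This proves (a).

For $e'\in\mathcal V$, bracket $X_0$ once with $e'\cdot\partial_q$ and $2k-2$ times with $e\cdot\partial_q$. The result shows that $\mathcal V$ is invariant under $\operatorname{diag}(\alpha_{v'}e_{v'}^{2k-2})$. In case (b), Vandermonde's determinant gives $\partial_{p_{v'}}\in\mathcal M$ for every neighbour $v'$ of $v$. We conclude by connectedness. ∎

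## 4 Non-existence of invariant states for networks with anharmonic springs

Consider the graph on $\{1,2,3,4\}$ with edges $12,13,23,14,24$ and baths at $3,4$. The auxiliary notation of this section is independent of Section 2.

**Theorem 4.1.** *There are strictly convex quartic potentials $U_v,V_{vv'}$ on this graph, frictions $\gamma_3,\gamma_4>0$ and a constant $C_*$ such that the following holds whenever $T_3>C_*T_4>0$.*

*(i) Condition (H) holds, and from every initial point*
$$\mathbb P\Big(\liminf_{t\to\infty}\frac{H(q_t,p_t)}t>0\Big)>0 .$$
*In particular there is no steady state.*

*(ii) Join a further bath site $5$, with arbitrary $\gamma_5,T_5>0$ and the quartic pinning given below, to site $1$ by the spring $\varkappa r^2/2$. Add $\varkappa q_2^2/2$ to $U_2$. The resulting network is controlled by its baths, and the conclusions of (i) hold for all sufficiently small $\varkappa>0$.*

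**Remark 4.1.** The first network satisfies all the hypotheses of the main theorem of [CEHR] except control of the graph. The second satisfies all of them except that one spring is harmonic. For springs of unequal degrees, [CEHR] anticipates slower convergence to the steady state. Theorem 4.1 shows that the steady state itself can be lost.

### 4.1 Setting and notation

We treat both parts together, with $\varkappa=0$ corresponding to (i). The potential energy is
$$\begin{aligned}
&\frac{\alpha_{12}}4(q_1-q_2)^4+\frac14\sum_{i=1,2}\Big[\alpha_0q_i^4+\alpha_3(q_3-q_i)^4+\alpha_4(q_4-q_i)^4\Big]+\frac14\sum_{v=3}^5q_v^4\\
&+\frac g{12}\Big[(q_4-q_2)^3-(q_4-q_1)^3-\tfrac14(q_1-q_2)^3\Big]+\kappa_0V_2+\frac\varkappa2\big[(q_5-q_1)^2+q_2^2\big].
\end{aligned}$$
The $\alpha$'s are positive, with $8\alpha_{12}+\alpha_0+\alpha_3+\alpha_4=1$. The term $V_2$ is the sum of $q_v^2$ over all vertices and of $(q_v-q_{v'})^2$ over the first five edges. Once the $\alpha$'s and $g$ are fixed, we take $\kappa_0$ so large that all potentials are strictly convex.

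Write $q_1=s+u$, $q_2=s-u$ and $z=(\sqrt2s,q_3,q_4)$. Up to an additive constant,
$$\begin{aligned}H={}&\dot u^2+\tfrac12u^4+c_0u^2+\tfrac12|\dot z|^2+\tfrac12u^2\,z\cdot Mz+\tfrac g2u\,(\mathbf n\cdot z)^2+R(z)\\&+\tfrac12p_5^2+\hat U(q_5)-\varkappa q_5(s+u).\end{aligned} \tag{4.1}$$
Here $R$ and $\hat U$ are sums of a quadratic and a quartic form, $\mathbf n\cdot z=q_4-s$, and
$$z\cdot Mz=6\big[\alpha_0s^2+\alpha_3(q_3-s)^2+\alpha_4(q_4-s)^2\big].$$
The variable $u$ will store the energy. We shall tune two modes of $z$ so that the hot bath feeds one, the cold bath drains the other, and the oscillation of $u$ converts the first into the second.

Let $\mathsf c''=-\mathsf c^3$ with $\mathsf c(0)=1$ and $\mathsf c'(0)=0$, and let $\Theta$ be the period. Then $\mathsf c(t+\Theta/2)=-\mathsf c(t)$ and $2\mathsf c'^2+\mathsf c^4=1$. Writing $\langle\cdot\rangle$ for the mean in $t$, we have $\langle\mathsf c'^2\rangle=\langle\mathsf c^4\rangle=1/3$. The modes of $z$ are governed by Hill's equation
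$$\psi''+a\,\mathsf c^2\psi=0. \tag{4.2}$$

**Lemma 4.1.** *Let $(a_*,\phi_0,\phi_1)$ be $(0,1,0)$, the low branch, or $(3,\mathsf c',\mathsf c)$, the high branch. For small $\omega>0$ there is a continuous increasing function $a(\omega)$, with $a(\omega)-a_*\asymp\omega^2$, for which (4.2) has a solution*
$$\psi=C_\omega e^{i\omega t}\big(\phi_0+i\omega\phi_1+O(\omega^2)\big),\qquad C_\omega\sim\omega^{-1/2},\qquad\operatorname{Im}(\bar\psi\psi')=1 .$$
*The remainder is estimated in $C^1$. Under $t\mapsto t+\Theta/2$, the last factor of $\psi$ is unchanged on the low branch and changes sign on the high branch.*

The proof is in Appendix A.

When $\alpha_0=\alpha_4=0$, the eigenvalues of $M$ are $9\alpha_3,0,0$. Fix a small $\alpha_0>0$, keep $\alpha_4=0$, and choose $\alpha_3$ near $1/3$ so that the eigenvalues are $a_1=3$, $a_2=0$ and a small $a_3>0$. At this point
$$\frac{\partial a_1}{\partial\alpha_3}>0,\qquad\frac{\partial a_2}{\partial\alpha_3}=0,\qquad\frac{\partial a_2}{\partial\alpha_4}=6 .$$
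For small $\omega$ we can therefore adjust $\alpha_3$ and $\alpha_4\asymp\omega^2$ so that $a_1$ lies on the high branch and $a_2$ on the low branch, with the *same* exponent $\omega$. The eigenvalue $a_3$ lies on the low branch, with an exponent $\omega_3\in(\omega,\pi/\Theta)$.

Let $\psi_j$ be the corresponding solutions, and put $m_j=\langle|\psi_j|^2\rangle$ and $m_j'=\langle|\psi_j'|^2\rangle$. Let $e_j$ be orthonormal eigenvectors of $M$, with components $e_{jb}$ along $q_b$. As $\omega\to0$, the vector $e_2$ tends to the $q_4$ direction, and
$$m_1\sim\frac1{3\omega},\quad m_1'=O(\omega^{-1}),\quad m_2\sim\frac1\omega,\quad m_2'\sim\omega,\quad e_{14},e_{23}=O(\omega^2). \tag{4.3}$$
If afterwards $\alpha_0\to0$, then $e_1\to\pm(-1,\sqrt2,0)/\sqrt3$, and
$$e_{13}^2\to\tfrac23,\qquad e_{33}^2\to\tfrac13,\qquad m_3m_3'\to1. \tag{4.4}$$
Lemma 4.1 also gives $\langle\mathsf c\,\bar\psi_1\psi_2\rangle\to-i\langle\mathsf c^2\rangle$. So, for small parameters and $g\ne0$,
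$$\mathsf g:=\tfrac g2(\mathbf n\cdot e_1)(\mathbf n\cdot e_2)\langle\mathsf c\,\bar\psi_1\psi_2\rangle\ne0 .$$

### 4.2 The averaged dynamics

Define $A>0$, $\vartheta$ and $Z$ by
$$u=A\,\mathsf c(\vartheta),\qquad\dot u=A^2\mathsf c'(\vartheta),\qquad Z=(Q,P)=(Az,\dot z).$$
Let $\mathsf C$ be a periodic primitive of $\mathsf c$, and put
$$\hat p_5=p_5-\varkappa\mathsf C(\vartheta),\qquad h_5=\tfrac12\hat p_5^2+\hat U(q_5),\qquad\mathcal E=1+|Z|^2+h_5 .$$
We work in $\Omega=\{A>A_0,\ \mathcal E<A\}$. Below, $O(\cdot)$ denotes a pointwise bound, uniform in $\varkappa\in[0,1]$ and in large $A_0$.

In $\Omega$, (4.1) gives $\ddot u=-u^3+O(A)$. Hence $\dot A=O(1)$ and $\dot\vartheta=A+O(1/A)$. The pair $(q_5,\hat p_5)$ solves the Langevin equation in the potential $\hat U$, up to drifts of size $O(\varkappa)$. In particular
$$L(H-h_5)=\mathsf p+O(\varkappa\mathcal E),\qquad\mathsf p:=\sum_{b=3,4}\gamma_b(T_b-p_b^2). \tag{4.5}$$

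Let $\mathcal Q$ be the space of even polynomials in $Z$ of degree at most two, with smooth $\Theta$-periodic coefficients in $\vartheta$. For $f\in\mathcal Q$, (4.1) gives
$$Lf=A\,L_0f+L_1f+O\big((\varkappa+A^{-1})\mathcal E\big),\qquad L(f/A)=L_0f+O(\mathcal E/A), \tag{4.6}$$
where
$$L_0=\partial_\vartheta+P\cdot\partial_Q-\mathsf c^2MQ\cdot\partial_P,$$
$$L_1=-g\,\mathsf c\,(\mathbf n\cdot Q)\,\mathbf n\cdot\partial_P+\sum_{b=3,4}\gamma_b(T_b\partial_{p_b}^2-p_b\partial_{p_b}).$$

Lift $\vartheta$ to $\mathbb R$ and define complex amplitudes by
$$Z=\sqrt2\operatorname{Re}\sum_j\zeta_j(\psi_je_j,\psi_j'e_j),\qquad\text{that is,}\qquad\zeta_j=\frac{\bar\psi_j\,e_j\cdot P-\bar\psi_j'\,e_j\cdot Q}{\sqrt2\,i}.$$
In the variables $(\vartheta,\zeta)$ we have $L_0=\partial_\vartheta$. The coefficients of an element of $\mathcal Q$ become periodic functions multiplied by $1$ or by $e^{i(\pm\omega_i\pm\omega_j)\vartheta}$, where $\omega_1=\omega_2=\omega$.

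Let $\langle f\rangle$ be the mean in $\vartheta$ at fixed $\zeta$. Integrating the Fourier series of the coefficients shows that $f-\langle f\rangle\in L_0\mathcal Q$. Since $0<\omega<\omega_3<\pi/\Theta$, the mean lies in
$$\mathcal K=\operatorname{span}\{1,\ |\zeta_1|^2,\ |\zeta_2|^2,\ |\zeta_3|^2,\ \operatorname{Re}\zeta_1\bar\zeta_2,\ \operatorname{Im}\zeta_1\bar\zeta_2\}\subset\mathcal Q .$$

By the parities in Lemma 4.1, friction and noise do not couple modes $1$ and $2$ on average, and the term containing $g$ has no diagonal average. Also $\langle\bar\psi_j\psi_j'\rangle=i$. Hence $\bar Lf:=\langle L_1f\rangle$ acts on $\mathcal K$ as the generator of
$$\begin{aligned}
d\zeta_1&=(-\tfrac12\Gamma_1\zeta_1+i\mathsf g\zeta_2)\,dt+\sqrt{D_1}\,dB_1,\\
d\zeta_2&=(-\tfrac12\Gamma_2\zeta_2+i\bar{\mathsf g}\zeta_1)\,dt+\sqrt{D_2}\,dB_2,\\
d\zeta_3&=-\tfrac12\Gamma_3\zeta_3\,dt+\sqrt{D_3}\,dB_3 .
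\end{aligned} \tag{4.7}$$
The $B_j$ are independent complex Brownian motions with $\mathbb E|B_j(t)|^2=t$, and
$$\Gamma_j=\sum_{b=3,4}\gamma_be_{jb}^2>0,\qquad D_j=m_j\sum_{b=3,4}\gamma_bT_be_{jb}^2 .$$
This linear system is stable, because
$$\bar L\sum_j|\zeta_j|^2=\sum_j(D_j-\Gamma_j|\zeta_j|^2). \tag{4.8}$$
Let $N_j$ be the stationary mean of $|\zeta_j|^2$. The stationary mean of $\langle\mathsf p\rangle$, which is the net power supplied by the baths, is
$$\mathcal P=\gamma_3T_3+\gamma_4T_4-\sum_j\Gamma_jm_j'N_j=c_3T_3+c_4T_4 .$$
The coefficients $c_3,c_4$ do not depend on the temperatures, on $\kappa_0$ or on $\varkappa$.

**Lemma 4.2.** *The parameters can be chosen so that $c_3>0$.*

*Proof.* The stationary second moment equations of (4.7) give $\Gamma_3N_3=D_3$ and
$$D_1-\Gamma_1N_1=\Gamma_2N_2-D_2=\frac{4|\mathsf g|^2}{\Gamma_1+\Gamma_2}(N_1-N_2).$$
So $N_1$ and $N_2$ tend to $(D_1+D_2)/(\Gamma_1+\Gamma_2)$ as $g\to\infty$. Take $\gamma_4=1$, and let first $g\to\infty$ and then $\gamma_3\to0$. We obtain
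$$\frac{c_3}{\gamma_3}\longrightarrow1-e_{33}^2m_3m_3'-\frac{(e_{13}^2m_1+e_{23}^2m_2)(e_{14}^2m_1'+e_{24}^2m_2')}{e_{14}^2+e_{24}^2}.$$
Now let $\omega\to0$ and then $\alpha_0\to0$. By (4.3) and (4.4), the right side tends to
$$1-\tfrac13-\tfrac23\cdot\tfrac13=\tfrac49 .$$
It remains to choose $\alpha_0,\omega,\gamma_3,g$ in this order. ∎

### 4.3 Proof of Theorem 4.1

Fix the parameters as in Lemma 4.2 and put $C_*=1+|c_4|/c_3$, so that $\mathcal P>0$.

*Two auxiliary functions.* By (4.6) and (4.8), there are $f_1\in\mathcal Q$ and a small $\epsilon_0>0$ such that
$$\mathsf U=1+\sum_j|\zeta_j|^2+f_1/A+h_5+\epsilon_0q_5\hat p_5$$
satisfies $\mathsf U\asymp\mathcal E$ and $L\mathsf U\le C-c\,\mathsf U$ in $\Omega$, for small $\varkappa$ and large $A_0$. The last two terms of $\mathsf U$ are the usual Lyapunov function of a single damped oscillator.

Since (4.7) is stable, there is $f_2\in\mathcal K$ with $\bar Lf_2=\mathcal P-\langle\mathsf p\rangle$. Choose $f_3\in\mathcal Q$ with $L_0f_3=\mathcal P-\mathsf p-L_1f_2$. By (4.5) and (4.6),
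$$L(H-h_5+f_2+f_3/A)=\mathcal P+O\big((\varkappa+A^{-1})\mathsf U\big).$$
Put $\mathsf F=H-h_5+f_2+f_3/A-\epsilon\mathsf U$, with $\epsilon>0$ so small that $\epsilon C\le\mathcal P$. Decreasing $\varkappa$ and increasing $A_0$, we obtain in $\Omega$
$$\mathsf F\asymp A^4,\qquad L\mathsf F\ge c\,\mathsf U,\qquad\sum_{b}\big(|\partial_{p_b}\mathsf F|^2+|\partial_{p_b}\mathsf U|^2\big)\le C\mathsf U. \tag{4.9}$$

*The process can stay in $\Omega$.* Let $\mathsf W=\mathsf F^{-1}+\mathsf U^{12}\mathsf F^{-3}$. For large $A_0$, (4.9) gives $L\mathsf F^{-1}\le-c\mathsf F^{-2}$ and
$$L(\mathsf U^{12}\mathsf F^{-3})\le\mathsf F^{-3}(C-c\,\mathsf U^{12})+C\mathsf U^{12}\mathsf F^{-4}\le C\mathsf F^{-3}.$$
So $L\mathsf W\le0$ in $\Omega$. On $\partial\Omega$ either $A=A_0$ or $\mathcal E=A$, and in both cases $\mathsf W$ is bounded below by a positive constant. On the other hand, $\mathsf W\to0$ when $\mathcal E<2$ and $A\to\infty$. By optional stopping, there is a non-empty open set $O$ from which the process remains in $\Omega$ for ever with probability at least $1/2$.

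On this event, $\mathsf F$ has drift at least $c\,\mathsf U$, and its martingale part has bracket at most $C\int_0^t\mathsf U\,ds$. The strong law for martingales gives $\liminf\mathsf F/t>0$, hence $\liminf A^4/t>0$. The energy of the first four sites therefore grows at least linearly.

*Arbitrary initial points.* We check (H), using the module $\mathcal M$ of Section 3. It contains $\partial_{p_b}$ and $\partial_{q_b}$ at the bath sites. Three brackets of $X_0$ with $\partial_{q_3}$ give $\partial_{p_1}+\partial_{p_2}\in\mathcal M$. Two such brackets then give $u(\partial_{p_1}-\partial_{p_2})\in\mathcal M$. Two brackets with $\partial_{q_4}$ now give $g(\partial_{p_1}-\partial_{p_2})\in\mathcal M$. Thus (H) holds, and by Lemma 3.1 the set $O$ is reached with positive probability from every point.

In a steady state, $H(q_t,p_t)/t$ would tend to zero in probability. So there is no steady state. Finally, when $\varkappa>0$ the baths control the graph: site $5$ reaches site $1$, and then site $3$ reaches site $2$. ∎

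## Appendix A

### A.1 Proof of Lemma 2.1

Take a $\delta_0$-net of $\Sigma$ with at most $C\delta_0^{-n}\le E^n$ points. For a point $\omega$ of the net, put $\xi^{0}=\omega$ and $\Lambda_0=\{0\}$.

Suppose that $\xi^{r-1}$ is orthogonal to $\Lambda_{r-1}$, a space spanned by $r-1$ independent integer vectors of length at most $K$. If $\xi^{r-1}$ satisfies (2.4) with $\delta=\delta_r$, stop. Otherwise take a violating $m$, which cannot lie in $\Lambda_{r-1}$. Put $\Lambda_r=\Lambda_{r-1}+\mathbb Rm$, and let $\xi^r$ be the projection of $\xi^{r-1}$ on $\Lambda_r^\perp$.

Gram determinants of independent integer vectors are at least $1$, so $\operatorname{dist}(m,\Lambda_{r-1})\ge K^{-n}$. Hence $|\xi^r-\xi^{r-1}|\le K^n\delta_r$. The procedure stops at some $r\le n+1$. With $\xi=\xi^{r-1}$ and $\delta=\delta_r$,
$$|\xi-\omega|+\delta_0\le nK^n\delta_{r-1}+\delta_0\le\delta^{M-2}.$$
Each coordinate of $\xi$ exceeds $-\delta$, so it is non-negative by (2.4). ∎

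### A.2 Proof of Lemma 2.2

Start on the region where the non-angular coordinates lie in $(-2,2)$, with $Z=0$ and $R=W$. Suppose the Hamiltonian is $\mathsf H'=h+Z+R$, where $Z=\bar Z=O(\varepsilon)$ and $R=O(A)$ with $A\le\varepsilon$.

Put $g=\mathcal RR=O(A/\delta)$. The field $\{\cdot,g\}$ has coefficients $O(A\nu^{-7})$. Its flow $\psi_t$ is therefore defined for $0\le t\le1$ on a region smaller by $o(1)$, and $\psi_t=\mathrm{id}+O(A\nu^{-7})$. By (2.6),
$$\{\mathsf H',g\}=-Dg-S_0g+O(\varepsilon A\nu^{-7})=-\tilde R+O(A\nu).$$
Taylor's formula along the flow gives
$$\mathsf H'\circ\psi_1=\mathsf H'+\{\mathsf H',g\}+O(A^2\nu^{-7})=h+(Z+\bar R)+O(A\nu).$$
Since $\nu$ is at most a fixed negative power of $E$, a bounded number of steps suffices. ∎

### A.3 Proof of Lemma 3.1

By the support theorem, the first claim does not depend on the temperatures. We take them all equal to $1$, so that the finite measure $e^{-H}dq\,dp$ is invariant.

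Let $\mathcal A$ be the set of points $z$ with $P_t(z,O)=0$ for all $t>0$. Then $P_t\mathbf 1_{\mathcal A}=1$ on $\mathcal A$, and invariance gives $P_t\mathbf 1_{\mathcal A}=\mathbf 1_{\mathcal A}$ almost everywhere. The function $P_t\mathbf 1_{\mathcal A}$ is continuous, hence constant. Since $\mathcal A\cap O=\emptyset$, the constant is $0$ and $\mathcal A$ is empty.

Return to the original temperatures, and choose $z_0$ with $p_1(\cdot,z_0)\not\equiv0$. By the first claim, for each $z$ there is $t$ with $p_t(z,z_0)>0$. The set $\{t:p_t(z_0,z_0)>0\}$ is non-empty, open and closed under addition, so it contains a half-line. By compactness, $p_t(\cdot,z_0)>0$ on $\mathcal C$ for all large $t$. Take for $B$ a closed ball on which $p_1(z_0,\cdot)>0$, and apply the Chapman–Kolmogorov equation. ∎

### A.4 Proof of Lemma 4.1

At $a=a_*$, the functions $\phi_0$ and $t\phi_0+\phi_1$ solve (4.2) and have Wronskian $1$. In the basis given by their initial data, the monodromy matrix over one period is $\begin{pmatrix}1&\Theta\\0&1\end{pmatrix}$. By variation of constants, the derivative of its trace with respect to $a$ is
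$$-\Theta\int_0^\Theta\mathsf c^2\phi_0^2\,dt<0 .$$
Setting the trace equal to $2\cos\omega\Theta$ therefore defines $a(\omega)$.

The first row of the eigenvalue equation shows that the eigenvector for $e^{i\omega\Theta}$ is $(1,\,i\omega+O(\omega^2))$. On $[0,\Theta]$ the corresponding solution is $\phi_0+i\omega(t\phi_0+\phi_1)+O(\omega^2)$, and it has $\operatorname{Im}(\bar\psi\psi')=\omega+O(\omega^2)$. Normalising gives the stated expansion.

The coefficient $\mathsf c^2$ has period $\Theta/2$ and the eigenvalue is simple, so $\psi(t+\Theta/2)=\pm e^{i\omega\Theta/2}\psi(t)$. For small $\omega$ the sign is determined by $\phi_0$. ∎
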